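\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\title[Supercritical SQG with vanishing noise]
{Global regularity for supercritical quasi-geostrophic equations with vanishing transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the surface quasi-geostrophic equation with supercritical dissipation $D^\gamma$ and smooth data of arbitrary size. For $\frac23<\gamma<1$ we prove that an explicit, spatially smooth transport noise, whose size tends to zero, makes the solution globally smooth with overwhelming probability. In the associated diffusive limit we find the optimal uniform H\"older exponent $\frac\gamma2$, which exceeds the critical exponent exactly when $\gamma>\frac23$. In the whole range $0<\gamma<1$ we obtain global regularity with high probability from a large smooth noise driven by one Brownian motion.
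\end{abstract}
\maketitle

\section{Introduction}
The dissipative surface quasi-geostrophic equation on $\T^2=\mathbb R^2/2\pi\mathbb Z^2$ reads
\begin{align}\label{sqg}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta+D^\gamma\theta=0,\qquad (t,x)\in(0,\infty)\times\T^2;\\
u=\nabla^\perp D^{-1}\theta;\\
\theta(0,x)=\theta_0(x),
\end{cases}
\end{align}
where $D=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Additive constants play no role, so we always take $\theta_0$ with zero mean. Smooth solutions satisfy
\begin{align}\label{cons}
\|\theta(t)\|_\infty\le\|\theta_0\|_\infty,\qquad
\|\theta(t)\|_2^2+2\int_0^t\|D^{\gamma/2}\theta\|_2^2\,ds=\|\theta_0\|_2^2 .
\end{align}
The scaling $\theta\mapsto\lambda^{\gamma-1}\theta(\lambda^\gamma t,\lambda x)$ singles out the critical spaces $H^{2-\gamma}$, $B^{1+2/p-\gamma}_{p,q}$ and $C^{1-\gamma}$, the last being the largest. For $0<\gamma<1$ both bounds in \eqref{cons} are weaker than critical.

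For $\gamma=1$ all smooth solutions are global, by Kiselev, Nazarov and Volberg \cite{KNV} and Caffarelli and Vasseur \cite{CV}. For $\gamma<1$ the local theory in critical spaces was developed by Miura \cite{Mi} and by Biswas, Martinez and Silva \cite{BMS}, among others. D.~Li \cite{Li} proved that the local solution has the optimal Gevrey regularity. The main question left by this theory is whether large solutions stay smooth. They do if the dissipation is only logarithmically supercritical \cite{DKSV}, if $1-\gamma$ is small depending on the data \cite{CZV}, or as long as a H\"older norm of exponent above $1-\gamma$ stays finite \cite{CW08}. On the other hand, singularities from smooth data have recently been constructed for the related inviscid porous media equation \cite{Zh,Dai}.

We show here that singularities of \eqref{sqg}, if they occur, are removed by an arbitrarily small random perturbation of the velocity when $\gamma>\frac23$. Consider the Stratonovich equation
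\begin{align}\label{ssqg}
d\theta+(u\cdot\nabla\theta+D^\gamma\theta)\,dt+\sum_k\sigma_k\cdot\nabla\theta\circ dB^k=0,
\qquad u=\nabla^\perp D^{-1}\theta,\qquad\theta(0)=\theta_0 .
\end{align}
The $\sigma_k$ are finitely many smooth divergence-free fields, and the $B^k$ are independent real Brownian motions. Such a noise only rearranges $\theta$. In particular \eqref{cons} holds unchanged along every path, and at small scales the equation is as supercritical as before. For $\theta_0\in C^\infty$ there is a unique maximal smooth solution (Section 2). We denote its lifespan by $T_*$.

Three lines of earlier work are closest to ours.

1) Galeati \cite{Ga} observed that a transport noise of high frequency acts, in weak topologies, as an extra Laplacian. Flandoli and Luo \cite{FL} and Flandoli, Galeati and Luo \cite{FGL21} used this to delay blow-up by a strong noise. Agresti \cite{Ag1,Ag2} extended the method to reaction-diffusion systems and to slightly hyperviscous Navier--Stokes equations. These arguments use the dissipation of the equation to control a regularity-determining norm uniformly in the noise. In \eqref{ssqg} the dissipation controls only $H^{\gamma/2}$, and we shall see that the critical norm $H^{2-\gamma}$ is not uniformly bounded.

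2) Spatially rough Kraichnan noise gives uniqueness and anomalous regularization for weak solutions of active scalars. See Coghi and Maurelli \cite{CM}, Bagnara, Galeati and Maurelli \cite{BGM}, and \cite{GLP}. Classical solutions are not available in that setting.

3) Strong deterministic stirring suppresses blow-up in aggregation equations. See Kiselev and Xu \cite{KX}, Bedrossian and He \cite{BH}, and Hopf and Rodrigo \cite{HR}. There it suffices to control a Lebesgue norm. For \eqref{sqg} one must control derivatives, which stirring makes larger.

Our noise is of the type used in \cite{Ga,FL}. For an integer $N\ge1$ and $\kappa>0$ let
\begin{align}\label{noise}
\Gamma_N=\{k\in\mathbb Z^2:\ N\le|k|\le2N\},\qquad
\sigma_k(x)=2\sqrt{\frac{\kappa}{|\Gamma_N|}}\;\frac{k^\perp}{|k|}\,\big(\cos k\cdot x+\sin k\cdot x\big),\quad k\in\Gamma_N .
\end{align}

\begin{thm}\label{thm1}
Let $\frac23<\gamma<1$, $0\le\beta<\frac{3\gamma-2}{2\gamma-1}$, $K>0$ and $\theta_0\in C^\infty(\T^2)$. For all $N\ge1$ and $N^{-\beta}\le\kappa\le1$, the solution of \eqref{ssqg}--\eqref{noise} satisfies
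\[
\PP(T_*<\infty)\le CN^{-K}.
\]
The constant $C$ depends only on $(\gamma,\beta,K)$ and an upper bound for $\|\theta_0\|_{H^s}$, where $s=s(\gamma,\beta,K)$.
\end{thm}

By the inequalities of Bernstein and Doob, the driving field $W=\sum_k\sigma_kB^k$ satisfies
\[
\E\sup_{t\le1}\|W(t)\|_{C^\alpha}\lesssim_{\alpha,\eta}\kappa^{1/2}N^{\alpha+\eta}\qquad\text{for every }\eta>0.
\]
Thus for $\kappa=N^{-\beta}$ the noise \emph{tends to zero} in $C^\alpha$ for all $\alpha<\beta/2$. The range of $\gamma$ does not depend on the data. If the shell may be changed finitely many times, global regularity holds almost surely (Remark \ref{as}).

The next theorem explains the number $\frac23$. Let $\Theta$ be the solution of the subcritical equation
\begin{align}\label{limit}
\partial_t\Theta+U\cdot\nabla\Theta+D^\gamma\Theta=\Delta\Theta,\qquad U=\nabla^\perp D^{-1}\Theta,\qquad\Theta(0)=\theta_0 .
\end{align}
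It is global and smooth (cf.\ \cite{CW99}).

\begin{thm}\label{thm2}
Let $\theta_0\in C^\infty(\T^2)$ and $T>0$, and let $\theta$ solve \eqref{ssqg}--\eqref{noise} with $\kappa=1$.
\begin{enumerate}
\item Let $\frac23<\gamma<1$, $0\le\alpha<1$ and $\eta,K>0$. With probability $1-O(N^{-K})$ we have $T_*=\infty$ and
\[
\sup_{0\le t\le T}\|\theta(t)-\Theta(t)\|_{C^\alpha}\le N^{-1+\frac{2\alpha}\gamma+\eta}.
\]
\item Let $0<\gamma<1$, $r>\frac\gamma2$ and $\theta_0\ne0$. For every $C_0>0$,
\[
\lim_{N\to\infty}\PP\big(T_*>T,\ \|\theta\|_{L^2(0,T;H^r)}\le C_0\big)=0 .
\]
\end{enumerate}
\end{thm}

So for $\gamma>\frac23$ the solutions converge in $C^\alpha$ for every $\alpha<\frac\gamma2$, and this exponent is optimal. For $\gamma<\frac23$ we have $\frac\gamma2<1-\gamma$, and none of the critical norms above stays bounded. A different noise covers that range.

\begin{thm}\label{thm3}
Let $0<\gamma<1$, $0<\delta<1$ and $\theta_0\in C^\infty(\T^2)$. There is a deterministic divergence-free field $\sigma\in C_c^\infty((0,\delta)\times\T^2)$ such that the following holds with probability at least $1-\delta$. The solution of \eqref{ssqg} with the single noise term $\sigma\cdot\nabla\theta\circ dB$ is global, and the flow of the noise is at all times within uniform distance $2\delta$ of a translation.
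\end{thm}

These results do not decide the deterministic problem \eqref{sqg}. We also stress that the field in Theorem \ref{thm3} is large. We do not know whether Theorem \ref{thm1} has an analogue for $\gamma\le\frac23$.

We briefly describe the mechanism behind Theorem \ref{thm1}. The noise converts large-scale gradients into fluctuations of frequency $N$ and amplitude at most about $(\kappa N)^{-1}$. It stretches these at the rate $A=\kappa N^2$, until they are dissipated at the Batchelor frequency $A^{1/\gamma}$ (cf.\ \cite{Ba}). The gradient of $\theta$ can therefore be as large as $A^{1/\gamma}/(\kappa N)$. Our condition on $(\gamma,\beta)$ says that this is still much smaller than $A$.

The difficulty is to prove the amplitude bound \emph{pointwise}, since the noise is explicitly computable only on second moments. We write the high frequencies as the solution of a fixed point equation for a time-averaged propagator acting on adapted processes. This operator is small on $L^2$ by a second moment estimate, and bounded on $L^\infty$ by the maximum principle. By interpolation it is a contraction on each $L^p$, $2\le p<\infty$, once $N$ is large.

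Section 2 fixes notation and records the local theory. The linear estimates are in Section 3. Sections 4, 5 and 6 contain the proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.

\section{Notation and preliminaries}
The notation $X\lesssim Y$ means $X\le CY$ with $C$ independent of $N$ and $\kappa$. We write $\langle\cdot,\cdot\rangle$ for the $L^2(\T^2)$ inner product. For a real even symbol $m$ we put
\[
\mathcal E_m(f)=\langle m(\nabla/i)f,f\rangle .
\]
The symbol of $D^{-1}$ is set to zero at the origin. Fix a radial $\phi\in C_c^\infty(\{|\xi|<2\})$ with $0\le\phi\le1$ and $\phi=1$ for $|\xi|\le1$. Let $P_{\le M}$ have symbol $\phi(\xi/M)$, and let $P_{>M}=1-P_{\le M}$. Summing over dyadic blocks gives, for $L\ge2$,
\begin{align}\label{log}
\|\nabla^\perp D^{-1}f\|_\infty\lesssim\|f\|_\infty\log L+L^{-1}\|\nabla f\|_\infty .
\end{align}
For $\operatorname{div}v=0$ and integers $j\ge0$ we shall use the classical Moser estimate
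\begin{align}\label{moser}
|\langle\nabla^j(v\cdot\nabla f),\nabla^jf\rangle|\lesssim_j
\big(\|\nabla v\|_\infty\|\nabla^jf\|_2+\|\nabla f\|_\infty\|\nabla^jv\|_2\big)\|\nabla^jf\|_2 .
\end{align}

Let $\mathcal D$ be the group of smooth diffeomorphisms of $\T^2$ with Jacobian one, with the $C^\infty$ topology. For $\Phi\in\mathcal D$ define
\[
D^r_\Phi f=\big(D^r(f\circ\Phi^{-1})\big)\circ\Phi .
\]
This operator does not change if $\Phi$ is composed on the left with a translation.

\begin{lem}[Local theory]\label{local}
Let $0<\gamma<1$, let $t\mapsto\Phi_t$ be a continuous path in $\mathcal D$, and let $f_0\in C^\infty$. The equation
\begin{align}\label{lag}
\partial_tf+\nabla^\perp D^{-1}_{\Phi_t}f\cdot\nabla f+D^\gamma_{\Phi_t}f=0,\qquad f(0)=f_0,
\end{align}
has a unique maximal smooth solution. It continues as long as $\|f\|_{H^3}$ is bounded. For integers $s\ge3$,
\begin{align}\label{tame}
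\frac d{dt}\|f\|_{H^s}^2\le C(1+\|f\|_{H^3})\|f\|_{H^s}^2 ,
\end{align}
where $C$ depends on $s$, $\gamma$ and finitely many derivatives of $\Phi_t$.
\end{lem}
\begin{proof}
The velocity in \eqref{lag} is divergence-free, and its $H^j$ norm is bounded by $C\|f\|_{H^j}$ for each $j\ge0$. So \eqref{moser} controls the transport term. The operator $D^\gamma_\Phi$ is nonnegative on $L^2$ and is pseudodifferential of order $\gamma$. Its commutator with $\nabla^s$ has order $s-1+\gamma\le s$. This proves \eqref{tame}. The same estimate holds for Galerkin approximations, which gives existence and the continuation criterion. Uniqueness follows from an $L^2$ estimate for the difference.
\end{proof}

The flow $d\Phi_t=\sum_k\sigma_k(\Phi_t)\circ dB^k$, $\Phi_0=\mathrm{id}$, is almost surely a continuous path in $\mathcal D$. By the It\^o--Wentzell formula, $\theta$ solves \eqref{ssqg} if and only if $f=\theta\circ\Phi_t$ solves \eqref{lag}. See \cite{Ku} for both facts. This defines the adapted maximal solution and $T_*$. It also gives \eqref{cons} pathwise, because $D^\gamma_\Phi f\ge0$ at a maximum of $f$. In particular $\|\theta(t)\|_2\le e^{-t}\|\theta_0\|_2$.

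Until Section 6 the noise is \eqref{noise}. We have $\sigma_k\cdot\nabla\sigma_k=0$. Since $\Gamma_N$ is invariant under rotation by $\pi/2$, we also have $\sum_k\sigma_k\otimes\sigma_k=2\kappa I$. Hence the It\^o correction is $\kappa\Delta$.

Let $v$ be a progressively measurable divergence-free field whose spatial derivatives of all orders are almost surely locally bounded in time. We write $f(t)=S(t,s)g$ for the solution of the linear equation
\begin{align}\label{lin}
df=(\kappa\Delta f-D^\gamma f-v\cdot\nabla f)\,dt-\sum_k\sigma_k\cdot\nabla f\,dB^k,\qquad f(s)=g .
\end{align}
It is constructed pathwise by the same change of variables. The operator $S(t,s)$ preserves $C^\infty$, is $\mathcal F_t$-measurable, and is pathwise a contraction on $L^2$ and on $L^\infty$.

\begin{lem}[Quadratic functionals]\label{quad}
Let $m$ be real, even and of polynomial growth. Smooth solutions of \eqref{lin} satisfy
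\begin{align}\label{ito}
d\mathcal E_m(f)=\Big(\mathcal E_{Qm}(f)-2\mathcal E_{|\xi|^\gamma m}(f)-2\langle m(\nabla/i)f,v\cdot\nabla f\rangle\Big)dt
-2\sum_k\langle m(\nabla/i)f,\sigma_k\cdot\nabla f\rangle\,dB^k,
\end{align}
where
\[
Qm(\xi)=\frac{4\kappa}{|\Gamma_N|}\sum_{k\in\Gamma_N}\frac{(\xi\cdot k^\perp)^2}{|k|^2}\big(m(\xi+k)-m(\xi)\big).
\]
If $m\in C^2(\mathbb R^2)$, then
\begin{align}\label{Qb}
|Qm(\xi)|\lesssim\kappa N^2|\xi|^2\sup_{|z|\le2N}|\nabla^2m(\xi+z)| .
\end{align}
\end{lem}
\begin{proof}
Write $\cos k\cdot x+\sin k\cdot x=ce^{ik\cdot x}+\bar ce^{-ik\cdot x}$ with $c=\frac{1-i}2$. Since $c^2+\bar c^2=0$, the cross terms cancel in $\mathcal E_m(\sigma_k\cdot\nabla f)+\mathcal E_m(\sigma_{-k}\cdot\nabla f)$. Hence $\sum_k\mathcal E_m(\sigma_k\cdot\nabla f)$ is the quadratic form with symbol
\[
\frac{4\kappa}{|\Gamma_N|}\sum_k\frac{(\xi\cdot k^\perp)^2}{|k|^2}\,m(\xi+k)=Qm(\xi)+2\kappa|\xi|^2m(\xi).
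\]
It\^o's formula now gives \eqref{ito}. For \eqref{Qb}, pair $k$ with $-k$ and use Taylor's formula.
\end{proof}

Lyapunov functionals of negative order for Kraichnan noise appear in \cite{CM,CDG}. We use a logarithmic weight. As observed by L\'eger \cite{Le}, such a weight nearly commutes with Lipschitz transport.

\begin{lem}[A logarithmic weight]\label{weight}
Let $\frac23<\gamma<1$. There are $\rho\in(0,1)$ and $c>0$ such that, for large $N$ and $0<\kappa\le1$, the symbol
\[
m(\xi)=\frac12\log\frac{N^{10}+|\xi|^2}{\rho^2N^2+|\xi|^2}
\]
satisfies $0\le m\lesssim\log N$ and
\begin{align}
&Qm(\xi)\le-c\kappa\min(|\xi|,N)^2+|\xi|^\gamma,\label{w1}\\
&|\langle m(\nabla/i)f,v\cdot\nabla f\rangle|\lesssim\|\nabla v\|_\infty\|f\|_2^2\,\log N\qquad\text{if }\operatorname{div}v=0 .\label{w2}
\end{align}
\end{lem}
\begin{proof}
Put $\mu_\rho(\zeta)=\frac12\log(\rho^2+|\zeta|^2)$. For $\zeta\ne0$ let $I_\rho(\zeta)$ be the mean over $1\le|z|\le2$ of
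\[
\sin^2\!\varphi\;\big(\mu_\rho(\zeta+z)-\mu_\rho(\zeta)\big),
\]
where $\varphi$ is the angle between $\zeta$ and $z$. We claim that for small $\rho$,
\begin{align}\label{Irho}
I_\rho(\zeta)\gtrsim(1+|\zeta|^2)^{-1}.
\end{align}
For $|\zeta|\le\frac14$ this is clear, since then $\mu_\rho(\zeta+z)-\mu_\rho(\zeta)\ge\frac12\log\frac{25}{17}$.

Now let $|\zeta|\ge\frac14$, and first take $\rho=0$. With $q=\min(|z|,|\zeta|)/\max(|z|,|\zeta|)$ we have
\[
\log|\zeta+z|=\log\max(|z|,|\zeta|)+\sum_{n\ge1}\frac{(-1)^{n+1}}nq^n\cos n\varphi .
\]
Against $\sin^2\varphi$, only the constant term and the term $n=2$ survive the angular mean. That mean equals
\[
\frac12\log_+\frac{|z|}{|\zeta|}+\frac{q^2}8 .
\]
This proves \eqref{Irho} for $I_0$. On $\frac14\le|\zeta|\le4$ we have $I_\rho\to I_0$ uniformly, because $\mu_\rho\to\mu_0$ in $L^1_{\mathrm{loc}}$ and uniformly away from the origin. On $|\zeta|\ge4$ we have $|I_\rho-I_0|\lesssim\rho^2|\zeta|^{-2}$. So \eqref{Irho} holds for some $\rho>0$, which we fix.

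After symmetrizing under $z\mapsto-z$, the integrand of $I_\rho$ and its $z$-gradient are $O((1+|\zeta|^2)^{-1})$ on $\frac12\le|z|\le3$. The mean over $z\in N^{-1}\Gamma_N$ therefore differs from $I_\rho$ by $O(N^{-1}(1+|\zeta|^2)^{-1})$. Taking $\zeta=\xi/N$ gives
\[
Q[\mu_\rho(\cdot/N)](\xi)\ge c\kappa\min(|\xi|,N)^2 .
\]
By \eqref{Qb}, the numerator in $m$ contributes at most
\[
CN^2\frac{|\xi|^2}{N^{10}+|\xi|^2}\le CN^{2-5\gamma}|\xi|^\gamma\le|\xi|^\gamma .
\]
This proves \eqref{w1}.

For \eqref{w2}, note that $m(\xi)=\int_{\rho N}^{N^5}\frac{r\,dr}{r^2+|\xi|^2}$. So $m(\nabla/i)$ is convolution over $\mathbb R^2$ with the even kernel $H(z)=\int_{\rho N}^{N^5}rG(rz)\,dr$, where $G$ is the kernel of $(1-\Delta)^{-1}$. Scaling gives $\int|z||\nabla H|\,dz\lesssim\log N$. Integrating by parts and symmetrizing,
\[
\langle m(\nabla/i)f,v\cdot\nabla f\rangle=-\frac12\int_{\T^2}\int_{\mathbb R^2}\big(v(x)-v(x-z)\big)\cdot\nabla H(z)\,f(x)f(x-z)\,dz\,dx,
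\]
and \eqref{w2} follows.
\end{proof}

For $T\ge1$ let $X_p$ be the $L^p$ space of progressively measurable functions on $\Omega\times[0,T]\times\T^2$, with the measure normalized to have mass one. Put $\mathcal L=\kappa\Delta-D^\gamma$ and
\[
Z[g](t)=-\sum_k\int_0^te^{(t-s)\mathcal L}P_{\le M}\operatorname{div}\big(\sigma_kg(s)\big)\,dB^k_s .
\]
The next estimate follows the treatment of stochastic convolutions in \cite{FGL24}.

\begin{lem}\label{conv}
Let $0<\gamma<1$, $M\ge1$, $2\le p<\infty$ and $j\in\{0,1\}$. Then, uniformly in $T$,
\[
\|\nabla^jZ[g]\|_{X_p}\lesssim_p\frac{M^{j+1}}N\|g\|_{X_p}.
\]
\end{lem}
\begin{proof}
Let $H_t$ be the kernel on $\T^2$ of $\nabla^je^{t\mathcal L}P_{\le M}\operatorname{div}$. The functions $\cos k\cdot x+\sin k\cdot x$ are orthogonal, and $|\Gamma_N|\sim N^2$. By Bessel's inequality,
\[
\sum_k|H_t*(\sigma_kg)|^2\lesssim\kappa N^{-2}\,|H_t|^2*g^2 .
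\]
Moreover
\[
\int_0^\infty\|H_t\|_2^2\,dt\lesssim\kappa^{-1}\sum_{0<|\xi|\le2M}|\xi|^{2j}\lesssim\kappa^{-1}M^{2j+2}.
\]
Apply the Burkholder--Davis--Gundy inequality at each fixed $(t,x)$. Then apply Young's inequality in $(t,x)$ to $g^2\in L^{p/2}$.
\end{proof}

\section{Linear estimates: the case $\frac23<\gamma<1$}
Let $\gamma,\beta,\kappa$ be as in Theorem \ref{thm1}, and note that $\beta<1$. Fix $\epsilon>0$ with
\[
13\epsilon\le\gamma^{-1}\big(3\gamma-2-\beta(2\gamma-1)\big).
\]
In particular $\epsilon<\frac1{13}$. Set
\begin{align}\label{par}
A=\kappa N^2,\qquad M=N^{1-2\epsilon},\qquad t_0=\frac{N^\epsilon}{\kappa M^2}=\frac{N^{5\epsilon}}A,\qquad
\lambda=N^\epsilon A^{1/\gamma},\qquad a=\frac{N^{4\epsilon}}{\kappa N}.
\end{align}
Since $\kappa\ge N^{-\beta}$, the choice of $\epsilon$ gives
\begin{align}\label{gap}
\frac{A^{1/\gamma}}{\kappa N}=A\,\kappa^{\frac1\gamma-2}N^{\frac2\gamma-3}\le AN^{-13\epsilon}.
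\end{align}
We record the consequences
\[
N\le A\le N^2,\qquad N\le\lambda\le N^4,\qquad t_0\le N^{-1/2},\qquad\kappa M\ge N^{11\epsilon},\qquad N^{-1}\le a\le1 .
\]
From now on $N$ is large, depending on the fixed parameters. In this section we assume that, almost surely and for all $t$,
\begin{align}\label{drift}
\|v(t)\|_\infty\le\kappa M,\qquad\|\nabla v(t)\|_\infty\le t_0^{-1}.
\end{align}
Define
\[
(\mathcal Tg)(t)=\mathbf 1_{t\ge t_0}\,\frac1{t_0}\int_{t-t_0}^tP_{>M}S(t,s)g(s)\,ds .
\]
This linear operator preserves progressive measurability.

\begin{lem}[Contraction]\label{contr}
Let $2\le p<\infty$. For $N$ large depending on $p$, and for every $T\ge1$, we have $\|\mathcal T\|_{X_p\to X_p}\le\frac12$.
\end{lem}
\begin{proof}
Let $g$ be smooth and $\mathcal F_s$-measurable, with $\|g\|_2$ bounded, and let $f(t)=S(t,s)g$. Apply \eqref{ito} with the symbol $1+m$, where $m$ comes from Lemma \ref{weight}. By \eqref{w2} the stochastic integrand is bounded, so the martingale has mean zero. The term $|\xi|^\gamma$ in \eqref{w1} is absorbed by the dissipation. Using \eqref{w2}, \eqref{drift} and $\|f(t)\|_2\le\|g\|_2$, we get
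\[
\kappa M^2\,\E\int_s^{s+t_0}\|P_{>M}S(t,s)g\|_2^2\,dt\lesssim\E\|g\|_2^2\,\log N .
\]
By density this holds for all $\mathcal F_s$-measurable $g\in L^2(\Omega\times\T^2)$. Since $\kappa M^2t_0=N^\epsilon$, Jensen's inequality and Fubini's theorem give
\[
\|\mathcal T\|_{X_2\to X_2}^2\lesssim N^{-\epsilon}\log N .
\]
The maximum principle gives $\|\mathcal T\|_{X_\infty\to X_\infty}\lesssim1$. The spaces $X_p$ are the Lebesgue spaces of a single measure space. By the Riesz--Thorin theorem,
\[
\|\mathcal T\|_{X_p\to X_p}\lesssim(N^{-\epsilon}\log N)^{1/p}.\qedhere
\]
\end{proof}

Next we bound the high frequencies that a slowly varying function can produce in time $t_0$. In the following lemma, $\|\cdot\|$ denotes the norm of $L^p(\Omega\times\T^2)$.

\begin{lem}\label{source}
Let $p\ge2$ be even. Let $g$ be smooth and $\mathcal F_s$-measurable, with $\|g\|_{C^2}$ bounded. For $s\le t\le s+t_0$,
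\[
\|P_{>M}S(t,s)g\|\lesssim_p\frac{N^\epsilon}M\Big(\|\nabla g\|+\frac1M\|\Delta g\|\Big).
\]
\end{lem}
\begin{proof}
Put $f=S(t,s)g$ and $w=f-g$. By It\^o's formula, the drift of $\int w^p\,dx$ is
\[
p\int w^{p-1}(\kappa\Delta f-D^\gamma f-v\cdot\nabla f)+\kappa p(p-1)\int w^{p-2}|\nabla f|^2 .
\]
After integration by parts, the two terms containing $\kappa$ add up to
\[
\kappa p(p-1)\int w^{p-2}\,\nabla g\cdot\nabla f=\kappa p(p-1)\int w^{p-2}|\nabla g|^2-\kappa p\int w^{p-1}\Delta g .
\]
We also have $\int w^{p-1}v\cdot\nabla w=0$ and $\int w^{p-1}D^\gamma w\ge0$. The stochastic integrands reduce to $-p\int w^{p-1}\sigma_k\cdot\nabla g$, and these are bounded.

Let $Y=\sup_{s\le t\le s+t_0}\|w(t)\|$. Taking expectations and using H\"older's inequality,
\[
Y^p\lesssim_pt_0\,Y^{p-1}\|v\cdot\nabla g+D^\gamma g+\kappa\Delta g\|_{L^\infty_tL^p(\Omega\times\T^2)}+\kappa t_0\,Y^{p-2}\|\nabla g\|^2 .
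\]
By \eqref{drift} and $\|D^\gamma g\|\lesssim\|\nabla g\|$, this yields
\[
Y\lesssim_p\big(\kappa Mt_0+\sqrt{\kappa t_0}\big)\|\nabla g\|+\kappa t_0\|\Delta g\| .
\]
To conclude, use $\kappa t_0=N^\epsilon M^{-2}$ and $\|P_{>M}g\|\lesssim M^{-1}\|\nabla g\|$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
We keep the parameters \eqref{par}. Implied constants may depend on $K$ and on one Sobolev norm of $\theta_0$. It suffices to treat large $N$. Define
\[
\tau=T_*\wedge\inf\big\{t<T_*:\ \|\nabla\theta(t)\|_\infty+\|\nabla u(t)\|_\infty\ge t_0^{-1}\big\},\qquad v=u\,\mathbf 1_{t<\tau}.
\]
By \eqref{log} with $L=N^2$ we have $\|v\|_\infty\lesssim\log N$. Hence \eqref{drift} holds. We shall prove
\begin{align}\label{goal}
\PP(\tau<\infty)\lesssim N^{-K}.
\end{align}

Step 1. Frequencies above $\lambda$. Let $s\ge3$ be an integer, $m=(N^2+|\xi|^2)^s$ and $Y=\mathcal E_m(\theta)$. By \eqref{Qb}, $|Qm|\lesssim_sAm$. Expanding $m$ binomially and using \eqref{moser}, we see that the transport term in \eqref{ito} is $O(t_0^{-1}Y)=O(AY)$.

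Thus for $t<\tau$ the drift of $Y$ is at most $\mathcal E_{(C_sA-2|\xi|^\gamma)m}(\theta)$. For $|\xi|^\gamma\ge C_sA$ this symbol is at most $-m$. For the remaining $\xi$ we have $m\lesssim A^{2s/\gamma}$. Since $\|\theta\|_2\lesssim e^{-t}$, the drift is at most
\[
-Y+CA^{1+2s/\gamma}e^{-2t}.
\]
Consequently
\[
e^tY(t)+CA^{1+2s/\gamma}e^{-t}
\]
is a nonnegative local supermartingale on $[0,\tau)$, with initial value $O(A^{1+2s/\gamma})$. It is almost surely bounded. By Lemma \ref{local}, almost surely either $\tau<T_*$ or $\tau=T_*=\infty$.

So $v$ is an admissible drift in \eqref{lin}. From now on we redefine $\theta(t)=S(t,0)\theta_0$ for all $t\ge0$. This changes nothing before $\tau$. After $\tau$ the transport term is absent, so the supermartingale property holds on $[0,\infty)$. By the maximal inequality, outside an event of probability $O(N^{-K})$,
\[
\|D^s\theta(t)\|_2\le e^{-t/2}N^{1+K/2}A^{s/\gamma}\qquad\text{for all }t\ge0 .
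\]
Recall that $A^{1/\gamma}=N^{-\epsilon}\lambda$ and $\lambda\le N^4$. Choose $s$ with $\epsilon s\ge K+20$. Outside the same event,
\begin{align}\label{tail}
\sup_{t\ge0}\|P_{>\lambda}\theta(t)\|_{H^3}\le N^{-2},\qquad\sup_{t\ge N}\|\theta(t)\|_{H^3}\le N^{-2}.
\end{align}

Step 2. Moment bounds. Write $\ell=P_{\le M}\theta$ and $h=P_{>M}\theta$. We claim that for even $p$ and $1\le T\le N$,
\begin{align}\label{mom}
\|h\|_{X_p}+M^{-1}\|\nabla\ell\|_{X_p}\lesssim_pa .
\end{align}
Both norms are finite by the maximum principle.

Since $\theta(t)=S(t,s)\theta(s)$ for every $s\le t$, we have
\[
h=\mathcal Th+\mathcal T\ell+\mathbf 1_{t<t_0}P_{>M}S(t,0)\theta_0 .
\]
Apply Lemma \ref{contr} to the first term. Apply Lemma \ref{source} to the other two, using $\|\Delta\ell\|_p\lesssim M\|\nabla\ell\|_p$. This gives
\begin{align}\label{hi}
\|h\|_{X_p}\lesssim_pN^\epsilon M^{-1}\big(1+\|\nabla\ell\|_{X_p}\big).
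\end{align}

The product $\sigma_k\ell$ has frequencies at least $N-2M>2M$, so $Z[\ell]=0$. Duhamel's formula for \eqref{lin} therefore reads
\begin{align}\label{duh}
\ell(t)=e^{t\mathcal L}P_{\le M}\theta_0-\int_0^te^{(t-s)\mathcal L}P_{\le M}\operatorname{div}(v\theta)\,ds+Z[h](t).
\end{align}
The kernel of $\nabla^2e^{t\mathcal L}P_{\le M}$ has $L^1$ norm $O(\min(M^2,(\kappa t)^{-1}))$. Its integral over $[0,N]$ is $O(\kappa^{-1}\log N)$. Also $\|v\theta\|_\infty\lesssim\log N$. By Lemma \ref{conv},
\begin{align}\label{lo}
\|\nabla\ell\|_{X_p}\lesssim_p\kappa^{-1}\log^2N+M^2N^{-1}\|h\|_{X_p}.
\end{align}

Insert \eqref{lo} into \eqref{hi}. The coefficient of $\|h\|_{X_p}$ on the right is $O(N^\epsilon M/N)=O(N^{-\epsilon})$, so this term can be absorbed. We obtain $\|h\|_{X_p}\lesssim a$. Then \eqref{lo} gives $\|\nabla\ell\|_{X_p}\lesssim\kappa^{-1}\log^2N\lesssim Ma$. This proves \eqref{mom}.

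Step 3. From moments to uniform bounds. We state this step in the form needed also in Section 5. Let $1\le T\le N$ and let $E$ be an event. Let $g=m(\nabla/i)(\theta-F)$, where $|m|\lesssim1$, $m$ is supported in $|\xi|\le2\lambda$, and $F$ is deterministic with $\|F\|_{C^1([0,T]\times\T^2)}\lesssim1$. We claim that
\begin{align}\label{sup}
\|\mathbf 1_Eg\|_{X_p}\lesssim_pa\ \text{ for all even }p
\quad\Longrightarrow\quad
\PP\Big(E\cap\Big\{\sup_{[0,T]\times\T^2}|g|>N^\epsilon a\Big\}\Big)\lesssim N^{-K}.
\end{align}

For $|\xi|\le2\lambda$, the coefficient $\hat\theta(t,\xi)$ is an It\^o process. By the maximum principle, its drift and the density of its quadratic variation are $O(\lambda^2)$. Hence
\[
\E|\hat\theta(t,\xi)-\hat\theta(t',\xi)|^8\lesssim\lambda^{16}|t-t'|^4\qquad\text{for }|t-t'|\le1 .
\]
Apply Kolmogorov's criterion, and sum over the $O(\lambda^2)$ modes and the $O(N)$ unit time intervals. We find $C_1=C_1(K)$ such that, outside an event of probability $O(N^{-K})$,
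\[
|g(t,x)-g(t',x')|\le N^{C_1}\big(|t-t'|^{1/4}+|x-x'|\big).
\]
Suppose this bound holds and $|g|>N^\epsilon a$ at some point. Since $a\ge N^{-1}$, we then have $|g|\ge\frac12N^\epsilon a$ on a subset of $[0,T]\times\T^2$ of relative measure at least $N^{-C_2}$, with $C_2=C_2(K)$. By Chebyshev's inequality, the probability that this happens within $E$ is $O_p(N^{C_2-\epsilon p})$. Taking $p$ large proves \eqref{sup}.

Step 4. Conclusion. By \eqref{mom}, we may apply \eqref{sup} to $P_{\le\lambda}h$ and to the components of $M^{-1}\nabla\ell$, with $T=N$, $F=0$ and $E=\Omega$. Note that $P_{\le\lambda}\theta=\ell+P_{\le\lambda}h$. By Bernstein's inequality, outside an event of probability $O(N^{-K})$,
\[
\sup_{t\le N}\|\nabla P_{\le\lambda}\theta\|_\infty\lesssim\lambda N^\epsilon a .
\]
By \eqref{log} with $L=\lambda$, the Riesz transforms cost a factor $\log N$ on these frequencies. Combining this with \eqref{tail} and \eqref{gap},
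\[
\sup_{t\ge0}\big(\|\nabla\theta\|_\infty+\|\nabla\nabla^\perp D^{-1}\theta\|_\infty\big)
\lesssim1+\lambda N^{2\epsilon}a
=1+N^{7\epsilon}\frac{A^{1/\gamma}}{\kappa N}
\lesssim N^{-\epsilon}t_0^{-1}.
\]
If $\tau$ were finite, Step 1 would give $\tau<T_*$, and the quantity in parentheses would reach $t_0^{-1}$ at time $\tau$. This is impossible for large $N$. Thus \eqref{goal} holds, and Theorem \ref{thm1} follows. \qed

\begin{rem}\label{as}
The estimate \eqref{goal} also gives an almost sure statement. Take $\kappa=N^{-\beta}$, with $N$ so large that $\PP(\tau<\infty)\le\frac12$. If $\tau<\infty$, then $\theta(\tau)$ is smooth. Restart at time $\tau$ with a larger $N$, chosen in terms of $\|\theta(\tau)\|_{H^s}$ so that the conditional probability of another stop is at most $\frac12$, and continue in this way. By the strong Markov property there are almost surely finitely many restarts. The resulting solution is almost surely global and smooth.
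\end{rem}

\section{Proof of Theorem \ref{thm2}}
Here $\kappa=1$ and constants may depend on $T$. We use the spaces $X_p$ on $[0,\max(T,1)]$.

Step 1. A comparison estimate. Let $N^{1/2}\le M\le N$ and $2\le p<\infty$, and put $Z=Z[\theta\mathbf 1_{t<T_*}]$. On the event $T_*>T$, the Duhamel formulas for $P_{\le M}\theta$ and $P_{\le M}\Theta$ give
\[
\theta-\Theta=P_{>M}\theta-P_{>M}\Theta+Z-\int_0^te^{(t-s)\mathcal L}P_{\le M}\operatorname{div}(u\theta-U\Theta)\,ds .
\]
The operator in the integral has norm $O((t-s)^{-1/2})$ on $L^p$. Furthermore
\[
\|u\theta-U\Theta\|_p\le\|u-U\|_p\|\theta\|_\infty+\|U\|_\infty\|\theta-\Theta\|_p\lesssim_p\|\theta-\Theta\|_p .
\]
Multiply by $e^{-Ct}$ with $C$ large, and absorb the integral by Young's inequality. Since $\Theta$ is smooth, $\|P_{>M}\Theta\|_\infty\lesssim M^{-2}\le N^{-1}$. We obtain, pathwise on this event,
\begin{align}\label{comp}
\|\theta-\Theta\|_{L^p_{t,x}}\lesssim_p\|P_{>M}\theta\|_{L^p_{t,x}}+\|Z\|_{L^p_{t,x}}+N^{-1}.
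\end{align}
The norms are taken over $[0,T]\times\T^2$.

Step 2. Proof of (1). We may assume $T\ge1$. Use Section 4 with $\beta=0$ and $7\epsilon\le\eta$. On $E=\{\tau=\infty\}$ the process considered there is the true solution, and $Z=Z[h]$. By \eqref{comp}, \eqref{mom} and Lemma \ref{conv},
\[
\|\mathbf 1_E(\theta-\Theta)\|_{X_p}\lesssim_pa .
\]
Apply \eqref{sup} to $P_{\le\lambda}(\theta-\Theta)$. Use \eqref{tail} for $P_{>\lambda}\theta$, and smoothness for $P_{>\lambda}\Theta$. In view of \eqref{goal}, with probability $1-O(N^{-K})$,
\[
\sup_{t\le T}\|\theta-\Theta\|_{C^\alpha}\lesssim\lambda^\alpha N^\epsilon a+N^{-2}\lesssim N^{-1+\frac{2\alpha}\gamma+6\epsilon}.
\]

Step 3. Proof of (2). Take $M=N^{1/2}$ and $p=2$. By Lemma \ref{conv}, $\|Z\|_{X_2}\lesssim N^{-1/2}$. So $\|Z\|_{L^2_{t,x}}\le N^{-1/4}$ with probability tending to one.

Suppose that this bound holds together with $T_*>T$ and $\|\theta\|_{L^2H^r}\le C_0$. Then \eqref{comp} gives
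\[
\|\theta-\Theta\|_{L^2_{t,x}}\lesssim N^{-r/2}+N^{-1/4}.
\]
Since $r>\frac\gamma2$, interpolation shows that $\|\theta-\Theta\|_{L^2H^{\gamma/2}}$ is bounded by a deterministic quantity tending to zero. Now consider
\[
J(f)=\int_0^T\Big(\|f\|_2^2+2(T-t)\|D^{\gamma/2}f\|_2^2\Big)dt,
\]
which is continuous on $L^2H^{\gamma/2}$. Integrating \eqref{cons} and the energy identity of \eqref{limit} in time, we get
\[
J(\theta)=T\|\theta_0\|_2^2,\qquad J(\Theta)=T\|\theta_0\|_2^2-2\int_0^T(T-t)\|\nabla\Theta\|_2^2\,dt .
\]
The difference is a fixed positive number, because $\theta_0$ is not constant. This is a contradiction for large $N$. \qed

\section{Proof of Theorem \ref{thm3}}
In this section $0<\gamma<1$. We construct a noise whose flow oscillates rapidly among small shears, and we average \eqref{lag} over these oscillations. Averaging increases the dissipation by a power of the shear frequency, and the nonlinearity by at most its logarithm.

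For an integer $N\ge4$ consider the shears
\[
x\mapsto\big(x_1+\delta\cos(jx_2+\varphi),\,x_2\big),\qquad x\mapsto\big(x_1,\,x_2+\delta\cos(jx_1+\varphi)\big).
\]
Let $\bar K$ and $\bar L$ be the uniform averages of $D^{-1}_\Psi$ and $D^\gamma_\Psi$ over the two directions, the integers $N\le j<2N$, and $\varphi\in[0,2\pi]$. These operators commute with translations, so they are Fourier multipliers.

\begin{lem}\label{symb}
For $\xi\in\mathbb Z^2\setminus\{0\}$,
\[
0\le\bar K(\xi)\lesssim\frac{\log N}{|\xi|},\qquad\bar L(\xi)\gtrsim\delta^2N^\gamma|\xi|^\gamma .
\]
\end{lem}
\begin{proof}
Let $p_n(z)$ be the squared modulus of the $n$-th Fourier coefficient of $y\mapsto e^{-iz\cos y}$. By Plancherel's theorem,
\[
\sum p_n=1,\qquad\sum n^2p_n=\frac{z^2}2,\qquad\sum n^4p_n\le z^2+z^4 .
\]
By H\"older's inequality,
\begin{align}\label{bes}
\sum|n|\,p_n\le|z|,\qquad\sum|n|^\gamma p_n\gtrsim\min(z^2,|z|^\gamma).
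\end{align}
Expand $e^{i\xi\cdot x}\circ\Psi^{-1}$ in Fourier series. The average of $D^r_\Psi$ over the horizontal shears then has the symbol
\[
\sum_np_n(\delta\xi_1)\,\frac1N\sum_{N\le j<2N}|(\xi_1,\xi_2+nj)|^r .
\]
If $\xi_1=0$, only $n=0$ occurs.

Take $r=-1$. If $|\xi|\ge4N|n|$, the mean over $j$ is at most $2/|\xi|$. Otherwise $n\ne0$, and the numbers $\xi_2+nj$ are spaced $|n|$ apart. The mean over $j$ is then at most
\[
\frac CN\Big(\frac1{|\xi_1|}+\frac{\log N}{|n|}\Big)\lesssim\frac1{|\xi|}\Big(\frac{|n|}{|\xi_1|}+\log N\Big).
\]
Summing in $n$ with \eqref{bes} gives the bound $C|\xi|^{-1}\log N$.

Take $r=\gamma$. At least a quarter of the $j$ satisfy $|\xi_2+nj|\ge N|n|/4$. By \eqref{bes} the symbol is at least $c\delta^2N^\gamma|\xi_1|^\gamma$.

The vertical shears give the same bounds with $\xi_2$ in place of $\xi_1$.
\end{proof}

The next lemma is a version of the classical averaging principle.

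\begin{lem}\label{avg}
Let $\Psi^n:[0,T]\to\mathcal D$ be continuous paths, bounded in every $C^l$ uniformly in $n$ and $t$. Suppose that for all $t\le T$ and all trigonometric polynomials $g$,
\begin{align}\label{weak}
\int_0^tD^{-1}_{\Psi^n_s}g\,ds\to t\bar Kg,\qquad\int_0^tD^\gamma_{\Psi^n_s}g\,ds\to t\bar Lg\qquad\text{in }L^2 .
\end{align}
Suppose also that
\begin{align}\label{bar}
\partial_t\bar f+\nabla^\perp\bar K\bar f\cdot\nabla\bar f+\bar L\bar f=0,\qquad\bar f(0)=\theta_0,
\end{align}
has a smooth solution on $[0,T]$. Then for large $n$ the solution $f^n$ of \eqref{lag}, with path $\Psi^n$ and datum $\theta_0$, exists on $[0,T]$. Moreover $f^n\to\bar f$ in $C([0,T];H^3)$.
\end{lem}
\begin{proof}
Write the two equations as $\partial_tf^n=F_n(t,f^n)$ and $\partial_t\bar f=\bar F(\bar f)$. Put $R_n=F_n(t,\bar f)-\bar F(\bar f)$. We first claim that
\begin{align}\label{Rn}
\sup_{t\le T}\Big\|\int_0^tR_n\,ds\Big\|_2\to0 .
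\end{align}
By the uniform bounds on $\Psi^n$, the convergence in \eqref{weak} holds in $H^1$, uniformly in $t$. So \eqref{Rn} is true if $\bar f$ is replaced by a step function of time with values in trigonometric polynomials. The maps $F_n(t,\cdot)$ and $\bar F$ are locally Lipschitz from $H^3$ to $L^2$, uniformly in $n$ and $t$. Approximating $\bar f$ by such step functions proves \eqref{Rn}.

Let $w=f^n-\bar f$, and let $[0,T_n]\subset[0,T]$ be the maximal interval on which $\|w\|_{H^3}\le1$. On it, $w$ is bounded in $H^4$ by \eqref{tame}, and $\partial_tw$ is bounded in $L^2$, uniformly in $n$. The velocities are divergence-free and $D^\gamma_\Psi\ge0$, so
\[
\frac d{dt}\|w\|_2^2\le C\|w\|_2^2+2\langle R_n,w\rangle .
\]
Integrating by parts in time and using \eqref{Rn}, we see that $\int_0^t\langle R_n,w\rangle\,ds\to0$ uniformly on $[0,T_n]$. By Gronwall's inequality $w\to0$ in $L^2$, and by interpolation also in $H^3$, uniformly on $[0,T_n]$. Hence $T_n=T$ for large $n$.
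\end{proof}

We now prove Theorem \ref{thm3}.

Step 1. The averaged solution. By \eqref{moser} and Lemma \ref{symb}, solutions of \eqref{bar} satisfy
\[
\frac d{dt}\|\bar f\|_{H^3}^2\le\big(C\|\bar f\|_{H^3}\log N-c\delta^2N^\gamma\big)\|\bar f\|_{H^3}^2 .
\]
Local existence and higher regularity follow as in Lemma \ref{local}. So for large $N$ the solution is global and smooth, and $\|\bar f(\delta)\|_{H^3}\to0$ as $N\to\infty$.

The same energy estimate gives $c_0>0$ such that \eqref{sqg} has a global smooth solution for every smooth datum of $H^3$ norm at most $c_0$. Fix $N$ with $\|\bar f(\delta)\|_{H^3}\le c_0/2$.

Step 2. The noise. Given $n$, divide $[0,\delta]$ into $n$ equal cycles. Divide each cycle into $2N$ equal intervals, one for each choice of direction and of $j$. On each such interval $I$, choose $\chi_I,\tilde\chi_I\in C_c^\infty(\operatorname{int}I)$ with values in $[0,1]$. We require that $\tilde\chi_I=1$ on the support of $\chi_I$, and that $\chi_I=1$ on a subinterval $I'$ with $|I'|\ge(1-\frac1n)|I|$.

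If $I$ is horizontal with index $j$, put
\[
\psi(t,y)=\delta\chi_I(t)\cos jy,\qquad\sigma(t,x)=b\,\tilde\chi_I(t)\,\big(\partial_y\psi(t,x_2),\,1\big),
\]
where $b$ is a large constant. On vertical intervals exchange the two coordinates. The field $\sigma$ is smooth, divergence-free and compactly supported in $0<t<\delta$.

On a horizontal interval let $z_t=b\int_{\inf I}^t\tilde\chi_I\,dB$. By the Stratonovich chain rule, the flow started at time $\inf I$ is
\begin{align}\label{flow}
x\mapsto\Big(x_1+\psi(t,x_2+z_t)-\int_{\inf I}^t(\partial_t\psi)(s,x_2+z_s)\,ds,\ \ x_2+z_t\Big).
\end{align}
For an integer $l\ne0$ and $s<s'$ we have $\E e^{il(z_{s'}-z_s)}=\exp(-\frac12l^2b^2\int_s^{s'}\tilde\chi_I^2)$. Let $q$ be a bounded deterministic function supported in $\operatorname{supp}\chi_I$. Computing second moments, and using equicontinuity in $t$, we get
\begin{align}\label{osc}
\sup_{t\in I}\Big|\int_{\inf I}^tq(s)e^{ilz_s}\,ds\Big|\to0\quad\text{in probability as }b\to\infty .
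\end{align}
In particular the integral in \eqref{flow} tends to zero in $C^\infty$, uniformly in $t$, in probability.

Let $\Phi_t$ be the flow started at time $0$. Let $c(t)\in\mathbb R^2$ be the sum of the translations by $z$ accumulated up to time $t$, and put $\Psi_t=\Phi_t-c(t)$. On a horizontal interval define
\[
\Sigma_t(x)=\big(x_1+\delta\chi_I(t)\cos(jx_2+\varphi_t),\,x_2\big),\qquad\varphi_t=jc_2(t),
\]
and define $\Sigma_t$ symmetrically on vertical intervals. Note that $\Sigma_t=\mathrm{id}$ at the endpoints of each interval, and that $\varphi_t-jz_t$ is constant on each interval.

By \eqref{flow}, \eqref{osc} and induction over the finitely many intervals, we can choose $b=b_n$ so large that, with probability at least $1-2^{-n}$,
\begin{align}\label{good}
\sup_{t\le\delta}\|\Psi_t-\Sigma_t\|_{C^n}\le\frac1n,\qquad
\Big|\int_{I'}e^{il\varphi_t}\,dt\Big|\le\frac{|I|}n\quad\text{for all $I$ and }1\le|l|\le n .
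\end{align}
Denote the resulting field and path by $\sigma^n$ and $\Psi^n$.

Step 3. Conclusion. By the Borel--Cantelli lemma, almost surely \eqref{good} holds for all large $n$. Fix such a realization. The paths $\Psi^n$ then lie in a compact subset of $\mathcal D$. For a trigonometric polynomial $g$ and $r\in\{-1,\gamma\}$, the map $\Psi\mapsto D^r_\Psi g\in L^2$ is uniformly continuous on this set.

By the first bound in \eqref{good}, we may replace $\Psi^n_t$ by $\Sigma_t$ in \eqref{weak}. By the second bound and Fej\'er's theorem, the mean of $D^r_{\Sigma_t}g$ over $I'$ approaches its mean over $\varphi\in[0,2\pi]$, uniformly in $I$. The sets $I\setminus I'$ have total length at most $\delta/n$. Each cycle has length $\delta/n$ and visits every direction and every $j$ once. Hence \eqref{weak} holds on $[0,\delta]$.

Since $D^r_{\Phi_t}=D^r_{\Psi_t}$, Lemma \ref{avg} applies to $f^n=\theta\circ\Phi_t$. For large $n$ the solution with noise $\sigma^n$ is therefore smooth on $[0,\delta]$, and $f^n(\delta)\to\bar f(\delta)$ in $H^3$. Since $\Psi^n_\delta\to\mathrm{id}$ in $C^\infty$, we have $\|\theta(\delta)\|_{H^3}\le c_0$ for large $n$. The noise vanishes after time $\delta$, so the solution is global by Step 1. Finally $|\Psi^n_t-\mathrm{id}|\le\delta+\frac1n\le2\delta$ for large $n$.

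Both conclusions thus hold almost surely for all large $n$. Their probability tends to one, and we take $\sigma=\sigma^n$ with $n$ large. \qed

\end{document}
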